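\documentclass[11pt]{article}
\usepackage{amsmath,amsfonts,amsthm,a4wide,amssymb,enumitem}
\setenumerate{topsep=3pt,parsep=-2pt,leftmargin=*}

\newcommand{\nP}{\ensuremath{\mathsf{\#P}}}
\newcommand{\nCSP}{\ensuremath{\mathsf{\#CSP}}}
\newcommand{\FP}{\ensuremath{\mathsf{FP}}}
\newcommand{\FL}{\ensuremath{\mathsf{FL}}}
\newcommand{\FNC}{\ensuremath{\mathsf{FNC}^2}}
\newcommand{\ModL}{\ensuremath{\mathsf{Mod}_p\mathsf{L}}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\clF}{\langle\mathcal{F}\rangle}
\newcommand{\Rad}{\mathrm{Rad}}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\title{The Parallel Complexity of Weighted \#CSP}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We determine which weighted counting constraint satisfaction problems can be solved efficiently in parallel. Let $\cF$ be any finite set of functions, on any finite domain, with algebraic complex values. We prove that the partition function of $\nCSP(\cF)$ is either \nP-hard or computable by uniform circuits of polynomial size and depth $O(\log^2 n)$. This strengthens the dichotomy theorems of Bulatov, of Dyer and Richerby, and of Cai and Chen, whose algorithms are sequential. The easy problems divide further: each is computable in logarithmic space or is \ModL-hard for some prime~$p$. The algorithm removes one congruence from all the variables at once, so it needs only a constant number of rounds.
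\end{abstract}

\section{Introduction}

A weighted counting constraint satisfaction problem is specified by a finite set $\cF$ of functions on a finite domain. An instance applies these functions to tuples of variables, and asks for the sum, over all assignments, of the product of their values. Every such problem is known to be either polynomial-time computable or \nP-hard. For non-negative weights on the Boolean domain, Dyer, Goldberg and Jerrum~\cite{DGJ} found that the easy problems are of two kinds. Either the sum factors over connected components, or it counts the solutions of a linear system. Both kinds have shallow circuits.

The algorithms for larger domains look quite different. They insert the constraints one at a time, and each step needs the outcome of the step before. This leaves open the possibility that some tractable partition function is inherently sequential. We show in Theorem~\ref{thm:main} that this does not happen, for any domain and any algebraic complex weights. A problem that is not \nP-hard can be solved by a constant number of rounds of logarithmic-space computation and linear algebra over small fields.

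\subsection{Weighted \nCSP}

Fix a finite domain $D$ and a finite set $\cF$ of functions $f:D^r\to\mathbb{C}$, of various arities, with algebraic values. An instance $I$ of $\nCSP(\cF)$ has variables $1,\ldots,n$ and a list of constraints. A constraint $C$ is a function $f_C\in\cF$ together with a tuple of variables, its scope. Write $s_C$ for the restriction of $s\in D^n$ to this scope. The problem is to compute
\[ Z(I)=\sum_{s\in D^n}\ \prod_C f_C(s_C). \]

On the Boolean domain, the problem was classified by Creignou and Hermann~\cite{CH} for relations, in~\cite{DGJ} for non-negative weights, and by Cai, Lu and Xia~\cite{CLX} for complex weights. On general domains, Bulatov and Grohe treated a single symmetric non-negative binary function. The following special case of their theorem is the only \nP-hardness result that we use.

\begin{theorem}[Bulatov and Grohe~\cite{BG}]\label{thm:BG}
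Let $H$ be a symmetric matrix with non-negative real algebraic entries. Suppose that, for some indices $x$ and $y$, we have $H_{xx}>0$, $H_{xy}>0$ and $H_{xx}H_{yy}\ne H_{xy}^2$. Then $\nCSP(\{H\})$ is \nP-hard.
\end{theorem}

Bulatov~\cite{Bul} proved the dichotomy for arbitrary relations, and Dyer and Richerby~\cite{DR} gave a simpler proof with a decidable criterion. Cai, Chen and Lu~\cite{CCL} extended this to non-negative weights. The general result is as follows.

\begin{theorem}[Cai and Chen~\cite{CC}]\label{thm:CC}
For every $\cF$, the problem $\nCSP(\cF)$ is in \FP\ or is \nP-hard.
\end{theorem}

The criterion in~\cite{CC} has three parts, the first of which is an orthogonality condition. Liu and Meng~\cite{LM} have recently taken that condition as the starting point for a study of decidability. Our criterion is also an orthogonality condition, and we claim no novelty for the position of the boundary. Our contribution is the algorithm. We do not assume Theorem~\ref{thm:CC}, so we also obtain a new proof of it.

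\subsection{Parallel constraint satisfaction}

For decision problems, the finer structure of the tractable cases has been studied for some time. Allender et al.~\cite{ABISV} classified the Boolean problems within polynomial time, and Larose and Tesson~\cite{LT} gave algebraic hardness criteria for all domains. The problems relevant to counting are those with a Mal'tsev polymorphism~\cite{BD07}. They are solved by the sequential algorithm of Bulatov and Dalmau~\cite{BD06}, on which the general counting algorithms are built. Dalmau and Larose~\cite{DL} showed that those which also have bounded width are in logarithmic space. A recent preprint of Delic and Syed~\cite{DS} treats the Mal'tsev decision problem in logarithmic space with counting. We do not use that work, and we claim no priority for the decision problem. Counting needs a more general intersection algorithm, Theorem~\ref{thm:int} below, which we prove directly.

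Several of our ideas have earlier sources. Frames come from~\cite{BD06,DR}, summation along congruences from~\cite{Bul}, and the classification of rows up to scalars from~\cite{CC}. The plan of Section~\ref{sec:int} follows the parallel algorithms for permutation groups with bounded orbits of Luks~\cite{Luks} and of Arvind, Kurur and Vijayaraghavan~\cite{AKV}. Lemma~\ref{lem:prim} is an analogue of Baer's three types of primitive group.

\subsection{Some Notation}

We compute in a fixed number field that contains the values of $\cF$, is closed under conjugation, and contains the $p$th roots of unity for all primes $p\le|D|$. A number is written as a vector of integer coordinates with a common denominator, not necessarily in lowest terms. Quotients and equality tests take logarithmic space. So do sums and products of polynomially many numbers or univariate polynomials~\cite{HAB}.

The class \FL\ consists of the functions computable in logarithmic space. The class \FNC\ consists of those computable by logspace-uniform circuits of polynomial size and depth $O(\log^2n)$. For a prime $p$, solvability of linear systems over $\mathbb{F}_p$ is complete for the class \ModL~\cite{BDHM}.

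A quantity is \emph{bounded} if it is at most a constant that does not depend on the instance. A computation is \emph{fast} if it has a bounded number of stages, each of one of the following kinds.
\begin{enumerate}[label=(\arabic*)]
\item A logarithmic-space computation.
\item The solution of polynomially many linear systems over prime fields of bounded size. For each system we obtain a solution, if there is one, and a basis of the kernel.
\end{enumerate}
Fast computations are in \FNC~\cite{BGH,Mul}. They remain fast if we run polynomially many side by side, or a bounded number in succession.

Let $\clF$ be the smallest set of functions that contains $\cF$ and the binary equality function, and is closed under the following operations.
\begin{enumerate}[label=(\arabic*)]
\item \emph{Gadgets}: from $g_1,\ldots,g_k$, form $x\mapsto\sum_y\prod_i g_i(z_i)$. Here $x$ and $y$ are tuples of variables, and each $z_i$ is a tuple of variables taken from $x$ and~$y$.
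\item \emph{Conjugation} $g\mapsto\bar g$, and \emph{inversion} $g\mapsto g^{-1}$, which inverts the non-zero values of $g$ and keeps the zeros.
\end{enumerate}
We identify a relation with its indicator function, so the support of $g$ is $g\cdot g^{-1}$. Dividing the arguments of a function into two groups turns it into a matrix. We call $\cF$ \emph{orthogonal} if, in every matrix obtained in this way from a function in $\clF$, any two rows are linearly dependent or orthogonal under the Hermitian inner product.

\subsection{Our Result}

\begin{theorem}\label{thm:main}
Let $\cF$ be a finite set of functions with algebraic complex values on a finite domain. If $\cF$ is not orthogonal then $\nCSP(\cF)$ is \nP-hard. If $\cF$ is orthogonal then $\nCSP(\cF)$ is in \FNC. In the latter case, $\nCSP(\cF)$ is in \FL\ or is \ModL-hard for some prime $p$ under logspace Turing reductions.
\end{theorem}

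\begin{proof}
Suppose that rows $x$ and $x'$ of some $g\in\clF$ are neither dependent nor orthogonal. The function
\begin{equation}\label{eq:gram}
H(x,x')=\Big|\sum_y g(x,y)\overline{g(x',y)}\Big|^2
\end{equation}
is in $\clF$, and is a symmetric non-negative matrix indexed by tuples. We have $H(x,x')>0$ and $H(x,x)>0$. The Cauchy--Schwarz inequality is strict for these rows, so $H(x,x')^2<H(x,x)H(x',x')$. Hardness follows from Theorem~\ref{thm:BG} and Lemma~\ref{lem:sim}, using a tuple of variables for each variable of the instance.

The second assertion follows from Lemma~\ref{lem:alg} below. The third is Lemma~\ref{lem:refine}, which is in the appendix.
\end{proof}

\begin{lemma}\label{lem:alg}
If $\cF$ is orthogonal then $\nCSP(\cF)$ has a fast algorithm.
\end{lemma}

Thus, unless $\nP\subseteq\FP$, every polynomial-time case of Theorem~\ref{thm:CC} is in \FNC. The last part of Theorem~\ref{thm:main} extends to all domains the division between product type and affine type in~\cite{DGJ}.

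Section~\ref{sec:tools} collects some tools. Section~\ref{sec:int} shows how to impose many Mal'tsev constraints at once, and Section~\ref{sec:sum} uses this to prove Lemma~\ref{lem:alg}.

\section{Useful tools for parallel algorithms}\label{sec:tools}

\subsection{Simulation}

The following lemma uses the familiar techniques of gadget replacement and interpolation.

\begin{lemma}\label{lem:sim}
For every finite $\mathcal{G}\subseteq\clF$, the problem $\nCSP(\mathcal{G})$ reduces to $\nCSP(\cF)$ in logarithmic space, with non-adaptive oracle queries.
\end{lemma}

\begin{proof}
It suffices to eliminate one function $g$ that is obtained in a single step from other available functions. Equalities are eliminated by identifying variables, using~\cite{Rei}. A gadget is eliminated by substitution, with new summation variables for each occurrence.

Suppose that $g=\phi\circ f$, where $\phi$ is conjugation or inversion, and that $g$ occurs $N$ times. Let $\Lambda$ be the set of products of $N$ non-zero values of $f$. Its size is polynomial in~$N$. For $\lambda\in\Lambda$, consider the assignments for which the product of $f$ over these $N$ scopes is $\lambda$. Let $c_\lambda$ be their total weight under the other constraints. Replacing every occurrence of $g$ by $k$ copies of $f$ gives the partition function $\sum_\lambda c_\lambda\lambda^k$. The values for $k=1,\ldots,|\Lambda|$ determine the $c_\lambda$ by Lagrange's formula. Since $\phi$ is multiplicative, the required answer is $\sum_\lambda c_\lambda\phi(\lambda)$.
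\end{proof}

\subsection{Mal'tsev algebras}

A \emph{Mal'tsev operation} satisfies $m(x,y,y)=m(y,y,x)=x$. All our algebras are finite and have such an operation $m$, possibly among others. Subalgebras are non-empty. We write $0$ and $1$ for the least and greatest congruences. A \emph{minimal} congruence is a cover of~$0$. We use the following standard facts~\cite{FM,Smith}.

\begin{enumerate}[label=(M\arabic*)]
\item Every reflexive subalgebra of $A^2$ is a congruence. Congruences permute, so they form a modular lattice. A surjective homomorphism $\phi$ maps a congruence $\xi$ to a congruence $\phi(\xi)$, and maps each $\xi$-class onto a $\phi(\xi)$-class.
\item Let $M(\alpha,\beta)$ be the subalgebra of $A^4$ generated by the tuples $(a,a,b,b)$ with $a\,\alpha\,b$ and the tuples $(a,b,a,b)$ with $a\,\beta\,b$. The \emph{commutator}
\[ [\alpha,\beta]=\{(a,b):(a,a,a,b)\in M(\alpha,\beta)\} \]
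is a congruence below $\alpha\wedge\beta$. It is symmetric and distributes over joins. For surjective $\phi$ we have $\phi([\alpha,\beta])=[\phi(\alpha),\phi(\beta)]$. The \emph{centraliser} of $\mu$ is the largest $\zeta$ with $[\zeta,\mu]=0$.
\item If $[\alpha,\beta]=0$ then $m$ is a homomorphism from $\{(x,y,z):x\,\alpha\,y\,\beta\,z\}$ to $A$. A congruence $\mu$ is \emph{abelian} if $[\mu,\mu]=0$. Each of its classes is then an abelian group, with any chosen element as zero, on which $m(x,y,z)=x-y+z$. If $\mu$ is also minimal, these groups are elementary abelian $p$-groups for one prime~$p$.
\item In a finite modular lattice whose least element is a meet of coatoms, every element is a join of atoms.
\end{enumerate}

\subsection{Constants and sorts}\label{sec:sorts}

In this subsection $\cF$ is orthogonal. A function on $D$ is \emph{definable} if it is obtained from a member of $\clF$ by fixing some arguments to constants. Definable functions are closed under gadgets, conjugation and inversion, because the constants can be fixed last. Any two rows of a definable matrix are dependent or orthogonal, because the fixed arguments can be counted among the row arguments.

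The definable relations include equality and the singletons. They are closed under conjunction, and also under projection, which is the support of a sum. Let $\mathbf{D}$ be the algebra on $D$ whose operations are all the polymorphisms of the definable relations. By the usual Galois correspondence~\cite{Gei}, the subalgebras of powers of $\mathbf{D}$ are exactly the non-empty definable relations.

The algebra $\mathbf{D}$ has a Mal'tsev operation, by the following argument (compare~\cite{BD07,DR}). The ternary operations of $\mathbf{D}$ form a subalgebra of $\mathbf{D}^{D^3}$. So the pairs
\[ \big((f(a,b,b))_{a,b\in D},\ (f(b,b,a))_{a,b\in D}\big), \]
as $f$ ranges over these operations, form a definable relation. Put $\mathbf{a}=(a)_{a,b}$ and $\mathbf{b}=(b)_{a,b}$. The three projections give the pairs $(\mathbf{a},\mathbf{b})$, $(\mathbf{b},\mathbf{b})$ and $(\mathbf{b},\mathbf{a})$. Rows $\mathbf{a}$ and $\mathbf{b}$ of this $0,1$-matrix are not orthogonal, so they are equal. Hence $(\mathbf{a},\mathbf{a})$ is in the relation, and the corresponding $f$ is a Mal'tsev operation. We fix one and call it~$m$.

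A \emph{sort} is a quotient $B/\theta$ of a subalgebra $B$ of $\mathbf{D}$. There are finitely many sorts, and subalgebras and quotients of sorts are again sorts, up to the obvious identifications. A function on a product of sorts is \emph{definable} if its pull-back to $D$, extended by zero, is definable.

\begin{lemma}\label{lem:sorts}
Definable functions on sorts are closed under gadgets, conjugation and inversion. The non-empty definable relations are the subalgebras of products of sorts. Any two rows of a definable matrix on sorts are dependent or orthogonal.
\end{lemma}

\begin{proof}
To sum over $B/\theta$, sum over $b\in B$ with the weight $(\sum_{b'}\theta(b,b'))^{-1}$. The rest of the first two assertions follows by pulling back to $D$.

For the third, let rows $x$ and $x'$ of $g$ be non-orthogonal, and define $H$ by~(\ref{eq:gram}). In the pull-back of $H$, the rows corresponding to $x$ and $x'$ are non-negative and are both positive in a column corresponding to~$x$. They are therefore dependent, so $H(x,x)H(x',x')=H(x,x')^2$. This is the case of equality in the Cauchy--Schwarz inequality for the two rows of~$g$.
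\end{proof}

\subsection{Frames}

In this subsection and in Section~\ref{sec:int}, the only operation is $m$. Algebras $A_i$ have bounded size and are given by their tables.

Let $E$ be a subalgebra of $A_1\times\cdots\times A_n$. A \emph{fork} of $E$ is a triple $(i,a,b)$ with $a\ne b$, such that some $u,u'\in E$ agree before coordinate $i$ and have $u_i=a$ and $u'_i=b$. We call $u,u'$ \emph{witnesses}. A \emph{frame} for $E$ is a non-empty subset of $E$ that contains witnesses for every fork. We always keep just $O(n)$ elements.

A frame generates $E$. Indeed, suppose that a generated element $t$ first differs from $s\in E$ at coordinate $i$, and let $u,u'$ witness $(i,t_i,s_i)$. Then $m(t,u,u')$ agrees with $s$ up to and including coordinate~$i$.

Suppose that $\phi$ is a homomorphism from $E$ to an algebra of bounded size, and that we know its values on a frame. We can \emph{adjoin} $\phi$ as a new last coordinate. This creates no forks, so the frame remains a frame. Adjoined coordinates can later be deleted in the same way.

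Let $\kappa_i$ be the algebra of pairs $(s,s')\in E^2$ that agree before coordinate~$i$.

\begin{lemma}\label{lem:basic}
Given a frame for $E$, the following can be computed in logarithmic space.
\begin{enumerate}[label=(\arabic*)]
\item A frame for each $\kappa_i$. In particular, we obtain a frame for $\kappa_1=E^2$.
\item The projection of $E$ onto a bounded set of coordinates, with a preimage of each tuple.
\item A frame for the elements whose projection onto these coordinates lies in a given subalgebra, or a report that there are none.
\end{enumerate}
\end{lemma}

\begin{proof}
For (1), list the coordinates of $s$ before those of $s'$. Take $(u,u)$ for every $u$ in the frame, and $(u,u')$ for each pair of witnesses to a fork at a coordinate $l\ge i$. For (2), choose one frame element for each projected value and close under $m$, again keeping one element for each value. This takes a bounded number of steps. For (3), apply (2) to each $\kappa_i$, using both copies of the given coordinates and both copies of coordinate~$i$.
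\end{proof}

\subsection{Gauss sums}

Let $V$ be a finite abelian group. A function $q:V\to\mathbb{C}^*$ is \emph{quadratic} if $q(0)=1$ and
\[ b(x,y)=\frac{q(x+y)}{q(x)q(y)} \]
is multiplicative in each argument. The values of $b$ are then roots of unity. So are those of $q$, since $q(kx)=q(x)^kb(x,x)^{\binom k2}$. The \emph{radical} is $R=\{z:b(z,y)=1\text{ for all }y\in V\}$. The restriction of $q$ to $R$ is a character, and
\begin{equation}\label{eq:rad}
\Big|\sum_{y\in V}q(y)\Big|^2=\sum_{z\in V}q(z)\sum_{y\in V}b(z,y)=|V|\sum_{z\in R}q(z).
\end{equation}
Hence the sum of $q$ is non-zero if and only if $q$ is identically $1$ on~$R$.

\begin{lemma}\label{lem:gauss}
Let $p\le|D|$ be prime, and let $q$ be quadratic on $V=\mathbb{F}_p^r$, with basis $e_1,\ldots,e_r$. Given the values $q(e_i)$ and $b(e_i,e_j)$, there is a fast algorithm for $\sum_{y\in V}q(y)$.
\end{lemma}

\begin{proof}
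Every value of $q$ or $b$ is an explicit product of the given values. Let $V_i$ be the span of $e_1,\ldots,e_i$, let $R_i$ be the radical of $q$ restricted to $V_i$, and put
\[ G_i(x)=\sum_{y\in V_i}q(x+y). \]
Thus $G_0(x)=q(x)$, and $G_r(x)$ is the required sum. Apply~(\ref{eq:rad}) to $y\mapsto q(y)b(y,x)$. It shows that $G_i(x)\ne0$ if and only if $q(z)b(z,x)=1$ for every $z$ in a basis of $R_i$. These are linear equations for $x$ over $\mathbb{F}_p$. Solve the equations for all $i$ simultaneously.

Since $G_i(x)=\sum_{c\in\mathbb{F}_p}G_{i-1}(x+ce_i)$, a non-zero sum over a coset of $V_i$ contains a non-zero sum over a coset of $V_{i-1}$. So the system has a solution whenever the required sum is non-zero. If there is no solution, return zero.

Otherwise fix a solution $x$. For each $i$ and $c$, look for $d\in ce_i+V_{i-1}$ with $b(d,y)=1$ for all $y\in V_{i-1}$. If $d$ exists then
\[ G_{i-1}(x+ce_i)=q(d)\,b(x,d)\,G_{i-1}(x). \]
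If not, then $b(ce_i,\cdot)$ is non-trivial on $R_{i-1}$, and $G_{i-1}(x+ce_i)=0$. We therefore obtain all the ratios $G_i(x)/G_{i-1}(x)$ in parallel. Return their product with $q(x)$.
\end{proof}

\section{Intersecting Mal'tsev constraints}\label{sec:int}

\begin{theorem}\label{thm:int}
There is a fast algorithm for the following problem. The input is a frame for a subalgebra $E$ of $A_1\times\cdots\times A_n$, where the $A_i$ have bounded size, together with subalgebras $B_i$ of the~$A_i$. The output is a frame for $E\cap(B_1\times\cdots\times B_n)$, or a report that this set is empty. If every $A_i$ satisfies $m(x,y,x)=x$, the algorithm runs in logarithmic space.
\end{theorem}

A \emph{target} is one of the conditions $s_i\in B_i$ that is to be imposed. Its \emph{size} is the cardinality of the projection of $E$ onto coordinate~$i$. The proof is by induction on the largest size of a target. Coordinates without a target do not enter the induction. We begin with the targets that cannot be simplified by passing to a quotient.

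A pair $(A,B)$, where $B$ is a proper subalgebra of $A$, is \emph{primitive} if
\begin{enumerate}[label=(\roman*)]
\item $B$ is not a union of classes of any non-zero congruence, and
\item $B$ meets every class of every minimal congruence.
\end{enumerate}
Let $\sigma$ denote the join of the minimal congruences of~$A$.

\begin{lemma}\label{lem:prim}
If $(A,B)$ is primitive then one of the following holds.
\begin{enumerate}[label=(\alph*)]
\item The only minimal congruence is $\sigma$, and its centraliser is $\sigma$.
\item The only minimal congruence is $\sigma$, and its centraliser is $0$.
\item There are exactly two minimal congruences, each is the centraliser of the other, and $\sigma$ is the only cover of either.
\end{enumerate}
In cases (a) and (c), $B$ has exactly one element in each class of each minimal congruence.
\end{lemma}

\begin{proof}
Let $\mu$ be minimal, with centraliser $\zeta$, and put
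\[ \rho=\{(a,m(a,b,b')):\ a\in A,\ b,b'\in B,\ a\,\mu\,b\,\zeta\,b'\}. \]
This is a subalgebra by (M3) and is reflexive by (ii), so it is a congruence. If $a\in B$ then $m(a,b,b')\in B$. So $B$ is a union of $\rho$-classes, and $\rho=0$ by (i). Taking $a=b$ shows that each $\zeta$-class contains at most one element of~$B$.

If $\zeta\ne0$, then $\zeta$ contains a minimal congruence $\nu$. Every $\nu$-class meets $B$, so $\zeta=\nu$. Also, any minimal congruence other than $\mu$ has zero meet with $\mu$, so it lies below $\zeta$ and equals it.

Thus $\zeta=\mu$ gives (a), and $\zeta=0$ gives (b). Otherwise $\zeta=\mu'$ is the only other minimal congruence, and the same reasoning shows that its centraliser is $\mu$. If $\xi>\mu$ then $[\xi,\mu']\ne0$, so $\xi\ge\mu'$ and $\xi\ge\sigma$. By symmetry, this gives (c).
\end{proof}

Now fix a primitive pair $(A,B)$ and surjective homomorphisms $\phi_j:E\to A$. Put $\alpha_j=\ker\phi_j$ and $\beta_j=\phi_j^{-1}(\sigma)$. Divide the indices into \emph{groups}, so that $j$ and $j'$ are in the same group when $\beta_j=\beta_{j'}$. For a group $J$, write $\beta_J$ for this common congruence, and put $\alpha_J=\bigwedge_{j\in J}\alpha_j$. The next lemma says that one group can be adjusted without disturbing the others.

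\begin{lemma}\label{lem:indep}
For every group $J$ and every congruence $\delta\le\beta_J$ of $E$,
\[ \Big(\delta\wedge\bigwedge_{l\notin J}\alpha_l\Big)\vee\alpha_J=\delta\vee\alpha_J. \]
\end{lemma}

\begin{proof}
We first show that, for $j\in J$, $l\notin J$ and every minimal congruence $\mu$ of $A$,
\begin{equation}\label{eq:noncomm}
[\mu,\phi_j(\alpha_l)]\ne0.
\end{equation}
Suppose not, and let $\zeta$ be the centraliser of $\mu$. Then $\xi=\phi_j^{-1}(\zeta)$ lies above $\alpha_l$. So $\xi=\phi_l^{-1}(\zeta')$, for a congruence $\zeta'$ with the same number of classes as~$\zeta$.

In case (b) of Lemma~\ref{lem:prim}, $\zeta=\zeta'=0$, and both $\beta_j$ and $\beta_l$ are the only cover of~$\xi$. In cases (a) and (c), every minimal congruence has $|B|$ classes, as does $\zeta'$, so $\zeta'$ is minimal. In case (a) we get $\beta_j=\xi=\beta_l$. In case (c), both $\beta_j$ and $\beta_l$ are again the only cover of~$\xi$. Each case contradicts $l\notin J$, which proves~(\ref{eq:noncomm}).

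It suffices to prove $(\delta\wedge\alpha_l)\vee\alpha_J=\delta\vee\alpha_J$ for a single $l\notin J$ and all $\delta\le\beta_J$, since we can then iterate. By Lemma~\ref{lem:prim}, each $\alpha_j$ with $j\in J$ is a meet of one or two lower covers of~$\beta_J$. So (M4) applies to the interval from $\alpha_J$ to $\beta_J$, and $\delta\vee\alpha_J$ is a join of covers of~$\alpha_J$.

Let $\psi$ be one of these covers, and choose $j\in J$ with $\psi\not\le\alpha_j$. By modularity, $\phi_j(\psi)$ is minimal. By~(\ref{eq:noncomm}) and (M2), $[\psi,\alpha_l]\not\le\alpha_j$. Since $[\psi,\alpha_l]\le\psi$, we obtain
\[ \psi=[\psi,\alpha_l]\vee\alpha_J\le[\delta\vee\alpha_J,\alpha_l]\vee\alpha_J\le(\delta\wedge\alpha_l)\vee\alpha_J. \qedhere \]
\end{proof}

\begin{lemma}\label{lem:search}
Assume Theorem~\ref{thm:int} for targets of size less than $k$. Let $(A,B)$ be primitive, with $|A|=k$. Suppose we are given a frame for $E$, coordinates $\phi_j$ that map $E$ onto $A$, the projection $\chi$ onto some pair of coordinates, and a value~$c$. There is a fast algorithm that finds $s\in E$ with $\chi(s)=c$ and $\phi_j(s)\in B$ for all $j$, or reports that there is none.
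\end{lemma}

\begin{proof}
Use Lemma~\ref{lem:basic} to compute a frame for $E_c=\{s\in E:\chi(s)=c\}$. We may assume that $E_c$ is non-empty. There are three cases.

\medskip\noindent{\bf Case 1: $\sigma\ne1$.}\quad
Both $A/\sigma$ and every $\sigma$-class have fewer than $k$ elements. The groups can be read off from projections of $E$ onto pairs of coordinates. For each group $J$, adjoin a coordinate $\tau_J=\phi_j/\sigma$ for some $j\in J$. Its kernel is~$\beta_J$.

For every $J$ and every $t\in A/\sigma$, test whether some element of $E_c$ has $\tau_J=t$ and satisfies the targets in~$J$. To do this, impose $\tau_J=t$ by Lemma~\ref{lem:basic}. The targets in $J$ then have size less than $k$, so induction applies. Let $T_J$ be the set of values $t$ that pass. It is empty or a subalgebra, since it is the image of an intersection of subalgebras.

By induction, look for $e\in E_c$ with $\tau_J(e)\in T_J$ for all~$J$. If there is none then the original problem has no solution. If $e$ exists, we claim that some solution has the same values of all the $\tau_J$ as~$e$.

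Consider a group $J$, and put $\delta=\ker\chi\wedge\beta_J$. Since $\tau_J(e)\in T_J$, the $\delta$-class of $e$ contains an element $e'$ that satisfies the targets in~$J$. By Lemma~\ref{lem:indep} and permutability, there is an element $e''$ with
\[ e\ \Big(\delta\wedge\bigwedge_{l\notin J}\alpha_l\Big)\ e''\ \alpha_J\ e'. \]
So $e''$ satisfies the targets in $J$, and agrees with $e$ on $\chi$, on $\tau_J$, and on every $\phi_l$ with $l\notin J$. Repeating this for each group proves the claim.

The algorithm does not carry out these successive corrections. It uses induction to impose all the conditions $\tau_J=\tau_J(e)$ on $E_c$. Every target then has size less than $k$, and one more use of induction finds a solution.

\medskip\noindent{\bf Case 2: $\sigma=1$, and (a) holds.}\quad
Here $A$ is simple and abelian. Since $m$ is its only operation, $A$ is $\mathbb{F}_p$ with $m(x,y,z)=x-y+z$, and $B$ is a point. The image of $E_c$ under $(\phi_j)_j$ is the affine span of the images of its frame. Fix a frame element $e$. Solve a linear system to write the required image as that of $e+\sum_u\lambda_u(u-e)$, where $u$ ranges over the frame and $0\le\lambda_u<p$. If this is possible, take $e$ and $\lambda_u$ copies of each $u$, and combine them along a balanced binary tree using
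\[ x\oplus x'=m(x,e,x'). \]
The result lies in $E_c$ and has the required image. Each of its coordinates is computable in logarithmic space.

\medskip\noindent{\bf Case 3: $\sigma=1$, and (b) or (c) holds.}\quad
In case (b), $A$ is simple and non-abelian. In case (c), $A$ is the product of its quotients by its two minimal congruences. These quotients are simple and non-abelian, and $B$ is the graph of a bijection between them. In that case, adjoin the two factors of each $\phi_j$ as coordinates. We now have surjections $\pi_l:E\to S_l$ onto simple non-abelian algebras. Each target restricts one $\pi_l$ to a subset, or links two of them by a bijection.

Call $l$ \emph{free} if $\pi_l(\ker\chi)=1$. Otherwise $\pi_l(\ker\chi)=0$, and $\pi_l$ is constant on $E_c$. Two maps $\pi_l$ with the same kernel determine each other through a bijection. Find these constants and bijections by Lemma~\ref{lem:basic}, and add them to the conditions. Finding values $y_l\in S_l$ that meet all the conditions is an undirected connectivity problem on the pairs $(l,y)$, so takes logarithmic space~\cite{Rei}. If there are no such values then there is no solution.

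Otherwise we construct $s\in E_c$ with $\pi_l(s)=y_l$ for all~$l$. Keep one free index for each kernel. It suffices to obtain the correct values at the indices that are kept.

Fix $e\in E_c$ and a kept index $j$. For a congruence $\xi$ of $E$, a \emph{$\xi$-list} is a family $(u_y)_{y\in S_j}$ in the $\xi$-class of $e$, with $\pi_j(u_y)=y$. The map $\pi_j$ sends $\ker\chi$ to $1$. It does the same to $\ker\pi_l$ for every other kept index $l$, since these kernels are distinct maximal congruences. By (M1) all these congruences have lists, and Lemma~\ref{lem:basic} finds them.

We next merge a $\xi$-list $(u_y)$ and a $\xi'$-list $(u'_y)$ into a $(\xi\wedge\xi')$-list. Consider the subalgebra of $E^4$ generated by the tuples
\[ (e,e,u_y,u_y),\qquad (e,u'_y,e,u'_y),\qquad (u_y,u_y,u_y,u_y)\qquad(y\in S_j). \]
Every member $(x_0,x_1,x_2,x_3)$ satisfies $x_0\,\xi\,x_2$, $x_1\,\xi\,x_3$, $x_0\,\xi'\,x_1$ and $x_2\,\xi'\,x_3$. The image of this subalgebra in $S_j^4$ is $M(1,1)$, because one application of $m$ to the images of the generators gives each $(a,a,b,b)$ and $(a,b,a,b)$. Put $a=\pi_j(e)$. Since $[1,1]=1$, for each $y$ some term in the generators gives a member with image $(a,a,a,y)$. The term depends only on $S_j$, $a$ and~$y$. For this member, put
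\[ z_y=m\big(m(x_3,x_2,e),\,m(x_1,x_0,e),\,e\big). \]
The Mal'tsev identities give $z_y\,\xi\,e$, $z_y\,\xi'\,e$ and $\pi_j(z_y)=y$, as required.

Merge all the lists along a balanced binary tree. Each coordinate of the result is computed by a formula of logarithmic depth over a bounded alphabet, so this takes logarithmic space. We obtain an element of $E_c$ that has the value $y_j$ at $j$, and agrees with $e$ at every other kept index. Do this for all kept $j$ in parallel, and combine the results with $\oplus$ as in Case~2. At each kept index, at most one of the combined elements differs from $e$, so the result is the required~$s$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:int}]
Let $k$ be the largest size of a target. The case $k=1$ is a direct check, so suppose $k>1$. For a target of size $k$, let $A$ be the projection of $E$ and let $B=B_i\cap A$. If $B$ is empty we stop, and if $B=A$ we discard the target.

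If $B$ is a union of classes of a non-zero congruence $\theta$, replace the target by the equivalent target on an adjoined coordinate with values in $A/\theta$. Otherwise, if $B$ misses a class of a minimal congruence $\mu$, adjoin a coordinate with values in $A/\mu$, and add the target that it lies in the image of~$B$. Impose all these new targets by induction. Every remaining target of size $k$ is then primitive.

There are boundedly many isomorphism types of primitive pair $(A,B)$. Take them in turn. For each type, we impose together all the targets of that type which still have size~$k$. To obtain the new frame, apply Lemma~\ref{lem:search} to $\kappa_i$, for every coordinate $i$ and all values $a,b$. Use the targets on both $s$ and $s'$, and let $\chi(s,s')=(s_i,s'_i)$ and $c=(a,b)$. The lemma applies because $\kappa_i$ contains the diagonal, so it projects onto $A$ at every target. The searches with $a\ne b$ give witnesses for all forks. Those with $a=b$ give an element if there is one.

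After this, every target is satisfied or has size less than $k$, since projections can only shrink. A final use of induction completes the algorithm.

For each $k$ there are boundedly many stages, each making polynomially many parallel calls for smaller $k$, on inputs of polynomial size. So the algorithm is fast. Linear systems arise only in Case~2 of Lemma~\ref{lem:search}. That case cannot occur if $m(x,y,x)=x$ holds, since the identity passes to subalgebras, products and quotients and fails in~$\mathbb{F}_p$.
\end{proof}

\begin{corollary}\label{cor:int}
Suppose we are given a frame for $E$, and the values on it of polynomially many homomorphisms $\phi_j$ to algebras of bounded size. There are fast algorithms that compute a frame for $\{s\in E:\phi_j(s)\in B_j\text{ for all }j\}$, where the $B_j$ are given subalgebras, and a frame for the image of $E$ under $(\phi_j)_j$.
\end{corollary}

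\begin{proof}
For the first, adjoin the $\phi_j$. For the second, a fork $(j,a,b)$ of the image corresponds to a pair $(s,s')\in E^2$ with $\phi_l(s)=\phi_l(s')$ for $l<j$, $\phi_j(s)=a$ and $\phi_j(s')=b$. These are conditions of the first kind on~$E^2$.
\end{proof}

\section{The Proof of Lemma~\ref{lem:alg}}\label{sec:sum}

Throughout this section, $\cF$ is orthogonal. Subalgebras, congruences and commutators now refer to all the operations of $\mathbf{D}$. Subalgebras and homomorphisms in this sense also respect $m$, so Corollary~\ref{cor:int} applies to them. The algorithm contains a fixed table of the sorts, of $m$ on each sort, and of their minimal congruences, each marked as abelian or not.

The algorithm maintains a \emph{state}, consisting of
\begin{enumerate}[label=(\arabic*)]
\item sorts $A_1,\ldots,A_n$, and a frame for a subalgebra $E$ of their product which projects onto each~$A_v$;
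\item a definable function $W$ with support $E$ and with $\sum_sW(s)=Z(I)$;
\item a fast \emph{evaluator}, which computes $W(s)$ for any $s\in E$, given the instance and the frames found so far.
\end{enumerate}
Initially $W(s)=\prod_Cf_C(s_C)$. A frame for $D^n$ can be written down directly, and Corollary~\ref{cor:int} imposes the conditions that each $s_C$ lies in the support of~$f_C$. We let $A_v$ be the projection of the result. If a support is ever found to be empty, we return zero.

In one \emph{round}, we choose for each $v$ a congruence $\mu_v$ of $A_v$ that is zero or minimal. The non-zero $\mu_v$ must be all abelian or all non-abelian. Put
\[ \Theta=\{(s,s')\in E^2: s_v\,\mu_v\,s'_v\text{ for all }v\}. \]
The round replaces $W$ by the function $W^+$ on $\prod_vA_v/\mu_v$ that is obtained by summing over each $\Theta$-class. This function is definable, by Lemma~\ref{lem:sorts}. We must find a frame for its support, and an evaluator. A frame for $\Theta$ is available from Corollary~\ref{cor:int}.

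We first give coordinates to the classes. Let $\Xi\le\Theta$ be any congruence of $E$. Call $v$ a \emph{pivot} of $\Xi$ if some pair in $\Xi$ first differs at coordinate~$v$.

\begin{lemma}\label{lem:pivot}
For every $s\in E$, projection onto the pivots is a bijection from the $\Xi$-class of $s$ to the product, over the pivots $v$, of the $\mu_v$-classes of the~$s_v$.
\end{lemma}

\begin{proof}
It is injective by the definition of a pivot. Let $v$ be a pivot. The pairs in $\Xi$ that agree before $v$ project at $v$ to a reflexive subalgebra of $A_v^2$. This is a non-zero congruence below $\mu_v$, so it equals~$\mu_v$. Given $t$ in the class of $s$ and $y\,\mu_v\,t_v$, choose such a pair $(u,u')$ with $u_v=t_v$ and $u'_v=y$. Then $m(t,u,u')$ is in the same class, agrees with $t$ before $v$, and has the value $y$ at~$v$. Setting the pivots in increasing order proves surjectivity.
\end{proof}

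For a pivot $v$ and $y\,\mu_v\,s_v$, write $s[v{\leftarrow}y]$ for the element of the $\Xi$-class of $s$ that has the value $y$ at $v$ and agrees with $s$ at the other pivots. Put
\[ g^\Xi_v(s,y)=W(s[v{\leftarrow}y]), \]
and let $g_v^\Xi(s,y)=0$ if $s\notin E$ or $y$ is not in the $\mu_v$-class of $s_v$. The graph of $(s,y)\mapsto s[v{\leftarrow}y]$ is a conjunction of $\Xi$ and equalities, so $g_v^\Xi$ is definable. Given a frame for $\Xi$, Corollary~\ref{cor:int} finds the pivots, and the element of any class with prescribed pivot values. Hence $g_v^\Xi$ has a fast evaluator.

The next lemma turns conditions on weights into targets.

\begin{lemma}\label{lem:type}
Let $P$ be a subalgebra of a product of sorts, with a given frame. Let $g(x,y)$ be definable, where $y$ ranges over a single sort. Suppose that $g$ has a fast evaluator and that the row $g(x,\cdot)$ is non-zero for each $x\in P$. Let the \emph{type} $\rho(x)$ be this row up to a scalar. Then $\rho$ is a homomorphism from $P$ onto an algebra with at most $|D|$ elements, and there is a fast algorithm for its table of~$m$. The types whose rows have non-zero sum form a subalgebra or the empty set.
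\end{lemma}

\begin{proof}
By Lemma~\ref{lem:sorts}, rows of different types are orthogonal, so there are at most $|D|$ types. The kernel of $\rho$ is the support on $P^2$ of $\sum_yg(x,y)\overline{g(x',y)}$. It is therefore definable, and so is a congruence. To find the table, evaluate the types on the frame and choose one representative of each. Apply $m$ to the representatives and evaluate again, until no new type appears. This takes at most $|D|$ steps. The last assertion holds because the support of $\sum_yg(x,y)$ is definable.
\end{proof}

We use Lemma~\ref{lem:type} with each $g_v^\Xi$, and then Corollary~\ref{cor:int}. Given a frame for $\Xi$, this is a fast algorithm for a frame for
\[ E^\Xi=\Big\{s\in E:\ \sum_yg_v^\Xi(s,y)\ne0\text{ for every pivot $v$ of }\Xi\Big\}. \]
For each kind of round, we will find $\Xi$ such that $E^\Xi$ is the union of the $\Theta$-classes with non-zero sum. The support of $W^+$ is then the image of $E^\Xi$ under the quotient maps, and Corollary~\ref{cor:int} gives its frame.

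\begin{lemma}\label{lem:nonab}
Suppose that the non-zero $\mu_v$ are non-abelian. The sum of $W$ over the $\Theta$-class of $s$ is
\[ W(s)\prod_v\frac{\sum_yg_v^\Theta(s,y)}{W(s)}, \]
where the product is over the pivots of~$\Theta$.
\end{lemma}

\begin{proof}
Fix a pivot $v$ and write $g=g_v^\Theta$. We show that, for $a\,\mu_v\,b\,\mu_v\,s_v$, the ratio $g(z,b)/g(z,a)$ is constant as $z$ ranges over the class of~$s$. Consider the definable matrix
\[ h\big((s,y_0,y_1,y_2,y_3),z\big)=\Theta(s,z)\,g(z,y_0)\,g(z,y_1)^{-1}g(z,y_2)^{-1}g(z,y_3). \]
Its row is non-zero exactly when $s\in E$ and all the $y_i$ are $\mu_v$-related to $s_v$. For $(y_0,y_1,y_2,y_3)$ of the form $(a,a,b,b)$ or $(a,b,a,b)$, such a row is the indicator of the class of~$s$. By Lemma~\ref{lem:sorts}, each non-zero row is therefore constant on that class or has sum zero. So the set $Q$ of indices of non-zero rows that are constant on the class is the support of $\sum_zh$. In particular, $Q$ is a subalgebra.

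The projection of $Q$ onto $(y_0,y_1,y_2,y_3)$ contains every generator of $M(\mu_v,\mu_v)$. Since $[\mu_v,\mu_v]=\mu_v$, we have $(s^0,a,a,a,b)\in Q$ for some $s^0$. Also $(s^0,a,a,a,a)$ and $(s,a,a,a,a)$ are in~$Q$. Applying $m$ to these three tuples gives $(s,a,a,a,b)\in Q$, which is what we wanted.

Thus, within one class, changing a pivot multiplies $W$ by a factor that does not depend on the other pivots. The formula follows from Lemma~\ref{lem:pivot}.
\end{proof}

In a non-abelian round we can therefore take $\Xi=\Theta$. To evaluate $W^+$ at a point of its support, find a preimage $s\in E$ by Corollary~\ref{cor:int}, and apply Lemma~\ref{lem:nonab}.

Now suppose that the non-zero $\mu_v$ are abelian. By (M3), the graph of $m$ on triples from a common $\Theta$-class is a subalgebra, so it is definable. The $\Theta$-class $X$ of any $s\in E$ is an abelian group with zero $s$ and addition $m(x,s,y)$. The bijection in Lemma~\ref{lem:pivot} is an isomorphism of groups.

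\begin{lemma}\label{lem:quad}
The function $q(x)=W(x)/W(s)$ is quadratic on~$X$.
\end{lemma}

\begin{proof}
Define $b(x,y)=q(x+y)/(q(x)q(y))$ and
\[ K(x,y,z)=\frac{b(x+y,z)}{b(x,z)\,b(y,z)}=\frac{q(x+y+z)\,q(x)\,q(y)\,q(z)}{q(x+y)\,q(x+z)\,q(y+z)}. \]
Extended by zero outside $X^3$, the function $K$ is definable. It equals $1$ whenever an argument is the zero of~$X$.

First index the rows by $(x,y)$ and the columns by $z$. Row $(0,0)$ is identically $1$ on $X$, and $K(x,y,0)=1$. By Lemma~\ref{lem:sorts}, every row is identically $1$ on $X$ or has sum zero. Row $(x,0)$ is of the first kind, so $\sum_{y,z}K(x,y,z)>0$ for every $x\in X$.

Now index the rows by $x$ and the columns by $(y,z)$. We have just shown that row $x$ is not orthogonal to row $0$, which is identically $1$ on $X^2$. So row $x$ is constant on $X^2$, and $K=1$ throughout $X^3$. Thus $b$ is multiplicative in its first argument, and by symmetry in its second.
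\end{proof}

This gives the evaluator for an abelian round. Find a preimage $s$ of the given point. By Lemma~\ref{lem:pivot} and (M3), $X$ is a product of elementary abelian groups, and we can compute a basis of each primary part. The function $b$ is trivial between different primary parts, so the sum of $q$ is the product of its sums over these parts. Evaluate $q$ on the basis elements and on their pairwise sums, apply Lemma~\ref{lem:gauss}, and multiply by~$W(s)$.

It remains to find the support. Let $\Rad$ be the set of pairs $(s,u)\in\Theta$ such that $u$ is in the radical of $q$, where $q$ is defined with $s$ as zero.

\begin{lemma}\label{lem:radical}
The relation $\Rad$ is a congruence of $E$, and there is a fast algorithm for its frame. The set $E^{\Rad}$ is the union of the $\Theta$-classes with non-zero sum.
\end{lemma}

\begin{proof}
For a pivot $v$ of $\Theta$ and $(s,u)\in\Theta$, put
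\[ g'_v\big((s,u),y\big)=W\big(m(s[v{\leftarrow}y],s,u)\big), \]
where $s[v{\leftarrow}y]$ is defined using $\Theta$. As before, the value is zero unless $y\,\mu_v\,s_v$. This function is definable and has a fast evaluator. Let $\rho_v$ be its type homomorphism on the algebra $\Theta$, from Lemma~\ref{lem:type}.

Take $s$ as zero, and write $d=s[v{\leftarrow}y]$. The ratio of the entries in rows $(s,u)$ and $(s,s)$, in column $y$, is
\[ \frac{q(d+u)}{q(d)}=q(u)\,b(d,u). \]
Hence $\rho_v(s,u)=\rho_v(s,s)$ if and only if $b(d,u)=1$ for all such $d$. As $v$ and $y$ vary, these elements $d$ generate $X$. Therefore
\[ \Rad=\{(s,u)\in\Theta:\rho_v(s,u)=\rho_v(s,s)\text{ for every pivot $v$ of }\Theta\}. \]
Both sides of each equation are homomorphisms of $(s,u)$. So $\Rad$ is a reflexive subalgebra of $E^2$, and hence a congruence. Corollary~\ref{cor:int} computes its frame, since each equation says that a pair of types lies in the diagonal.

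The $\Rad$-class of $s$ is the radical $R$, on which $q$ is a character. Apply Lemma~\ref{lem:pivot} to $\Rad$. It writes $R$ as a direct sum of subgroups, one for each pivot $v$ of $\Rad$. The sum of $W$ over the subgroup for $v$ is $\sum_yg_v^{\Rad}(s,y)$, and this is non-zero exactly when $q$ is trivial on that subgroup. Thus $s\in E^{\Rad}$ if and only if $q$ is trivial on $R$. By~(\ref{eq:rad}), this holds if and only if the sum over $X$ is non-zero.
\end{proof}

Both kinds of round are now complete. At the end of a round, we replace each sort by the corresponding projection of the new support, which restores condition (1) of the state.

We alternate the two kinds. In an abelian round, choose an abelian minimal congruence for every sort that has one, and put $\mu_v=0$ for the others. Do the same with non-abelian minimal congruences in the following round. A sort with more than one element has a minimal congruence of one kind or the other, so it becomes strictly smaller during these two rounds. After at most $2(|D|-1)$ rounds every sort is a singleton, and $Z(I)$ is the single value of~$W$.

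Each new frame, and each call of a new evaluator, uses a fast computation together with boundedly many batches of polynomially many calls to the previous evaluator. The lengths of the numbers grow polynomially in each round. There are boundedly many rounds, so the whole algorithm is fast. This proves Lemma~\ref{lem:alg}.\qed

\section{Appendix}

Here we prove the last assertion of Theorem~\ref{thm:main}. The division is the one that occurs for decision problems in~\cite{DL,LT}. We use the notation of Section~\ref{sec:sorts}.

\begin{lemma}\label{lem:refine}
Let $\cF$ be orthogonal. If no sort has an abelian minimal congruence then $\nCSP(\cF)$ is in \FL. Otherwise it is \ModL-hard, for some prime $p$, under logspace Turing reductions.
\end{lemma}

\begin{proof}
Suppose first that no sort has an abelian minimal congruence. Call an algebra \emph{neutral} if $[\xi,\xi]=\xi$ for all its congruences. Every subalgebra of $\mathbf{D}$ is neutral. Otherwise, factoring by a lower cover of $\xi$ that contains $[\xi,\xi]$ would give a sort with an abelian minimal congruence.

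A subdirect product of two neutral algebras is neutral. To see this, let the projections have kernels $\alpha_1$ and $\alpha_2$, and put $\eta=\xi\wedge\alpha_1$. Neutrality of the factors and modularity give
\[ \xi=[\xi,\xi]\vee\eta,\qquad \eta=[\eta,\eta]\vee(\eta\wedge\alpha_2)=[\eta,\eta]\le[\xi,\xi]. \]
So every subalgebra of a finite power of $\mathbf{D}$ is neutral, including the free algebra on three generators. In a neutral algebra the commutator equals the meet, so the congruence lattice is distributive. By Pixley's theorem~\cite{Pix}, we can choose the Mal'tsev operation $m$ so that also $m(x,y,x)=x$. The algorithm of Theorem~\ref{thm:int} then runs in logarithmic space. No abelian rounds are needed, so the algorithm of Section~\ref{sec:sum} solves no linear systems, and is in \FL.

Now suppose that some sort has an abelian minimal congruence, and take a class $X$ with more than one element. By (M3), $X$ is a vector space over some $\mathbb{F}_p$. The relation $w=x-y+z$ on $X$ is definable, as are the points of~$X$. A linear system over $\mathbb{F}_p$ can be expressed with these relations, by placing its constants on a fixed line in $X$. This preserves solvability. Pulling back to $D$, we obtain a finite set $\Gamma$ of relations in $\clF$ for which satisfiability with constants is \ModL-hard.

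We remove the constants by the pinning argument of~\cite{BD07}; see also~\cite{DGJ}. Replace each constant $a$ by a new variable $t_a$. Add the constraints from $\Gamma$ which say that $a\mapsto t_a$ is an endomorphism of~$\Gamma$. By M\"obius inversion over the partitions of $D$, a bounded number of queries to $\nCSP(\Gamma)$ count the solutions in which the $t_a$ are distinct. This count is the number of solutions of the original instance, multiplied by the number of automorphisms of~$\Gamma$. Finally, Lemma~\ref{lem:sim} reduces $\nCSP(\Gamma)$ to $\nCSP(\cF)$.
\end{proof}

\end{document}
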